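\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title[Random matrices with arbitrary independent entries]
{The dimension-free spectrum of random matrices\\ with arbitrary independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a symmetric random matrix $X$ whose entries are independent and integrable, but otherwise arbitrary, we prove that
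$$
\E\|X\|_{S_p}\asymp\max_{(u_k)}\E\Bigg[\Bigg(\sum_k\|Xu_k\|^p\Bigg)^{1/p}\Bigg],
\qquad 2\le p\le\infty,
$$
with universal constants, the maximum being over deterministic orthonormal bases. This removes the Gaussian assumption from a theorem of Lata{\l}a, van Handel and Youssef. The case $p=\infty$ proves the conjectures of Lata{\l}a and \'Swi\k{a}tkowski on Rademacher matrices and on matrices whose entries have regular moments. More generally, we give two-sided bounds for every unitarily invariant norm and, for symmetrically distributed entries, for the expected number of singular values above any level. We also characterize the infinite matrices with independent entries that are bounded on $\ell_2$.
\end{abstract}

\maketitle

\section{Introduction and main results}

The norm of a matrix is at least the Euclidean length of its longest row. For random matrices with independent centered entries, this bound is often of the correct order. Seginer \cite{Seg00} showed that this is so whenever the entries are identically distributed. Lata{\l}a, van Handel and Youssef \cite{LvHY18}, building on \cite{BvH16}, showed it for Gaussian entries with any pattern of variances. In its probabilistic form, their main theorem says that a symmetric matrix $X$ with independent centered Gaussian entries satisfies
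\begin{equation}\label{eq:lvhy}
\E\|X\|_{S_p}\asymp\E\|X\|_{\ell_p(\ell_2)},\qquad
\|X\|_{\ell_p(\ell_2)}:=\Bigg(\sum_i\|Xe_i\|^p\Bigg)^{1/p},
\end{equation}
for all Schatten norms with $2\le p\le\infty$, and likewise for the $p$th moments. They extended \eqref{eq:lvhy} to a class of distributions with heavier tails. The Gaussian theory has since been carried over to $\ell_p\to\ell_q$ norms \cite{LSt25,PT26}.

For general entries \eqref{eq:lvhy} is false: for weighted random signs and $p=\infty$, the two sides can differ by a factor $(\log n)^{1/4}$ \cite{Seg00}. Lata{\l}a and \'Swi\k{a}tkowski \cite{LS22} found an additional lower bound on the operator norm. They conjectured that it gives the correct order for random signs, and more generally for entries whose moments grow regularly. The best upper bounds known to us are due to Lata{\l}a \cite{Lat24} and Meller \cite{Mel25}. The former proved the conjecture for random signs up to a factor $\log\log\log n$, and without this factor for weights in $\{0,1\}$. The latter proved the conjecture for regular entries up to a power of $\log\log n$.

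In this paper we obtain two-sided bounds with no dimensional factor and no regularity assumption, for all unitarily invariant norms at once. Recall that such a norm has the form $\|M\|_{S_E}=\|(s_k(M))\|_E$, where $s_1(M)\ge s_2(M)\ge\cdots$ are the singular values and $\|\cdot\|_E$ is a \emph{symmetric norm} on $\mathbb{R}^n$, that is, one invariant under permutations and sign changes of the coordinates.

Two quantities enter the answer. The first is the sequence
$$
\rho_k(M):=\min_{I\subseteq[n],\,|I|<k}\ \max_{i\notin I}\Bigg(\sum_{j\notin I}M_{ij}^2\Bigg)^{1/2},\qquad 1\le k\le n,
$$
which depends only on the absolute values of the entries. For the second, call $\bu=(u_1,\ldots,u_m)$ a \emph{disjoint family} if the $u_k$ are deterministic unit vectors with pairwise disjoint supports, and put
$$
M[\bu]:=(\ip{u_1}{Mu_1},\ldots,\ip{u_m}{Mu_m},0,\ldots,0)\in\mathbb{R}^n.
$$
If $X$ has independent entries, then $X[\bu]$ has independent coordinates, each of which is a sum of independent real random variables.

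\begin{thm}\label{thm:main}
Let $X$ be an $n\times n$ symmetric matrix whose entries $X_{ij}$, $i\ge j$, are independent and centered. There is a disjoint family $\bu$, depending only on the law of $X$, such that for every symmetric norm $\|\cdot\|_E$
$$
\E\|X\|_{S_E}\asymp\E\|\rho(X)\|_E+\E\|X[\bu]\|_E.
$$
The lower bound holds for every disjoint family. Moreover, for $1\le p<\infty$,
$$
(\E\|X\|_{S_p}^p)^{1/p}\asymp(\E\|\rho(X)\|_{\ell_p}^p)^{1/p}
+\sup_{\bu}\,(\E\|X[\bu]\|_{\ell_p}^p)^{1/p}.
$$
All the constants are universal.
\end{thm}

For Gaussian entries the second terms can be dropped, and \eqref{eq:lvhy} follows (section \ref{sec:explicit}). For the operator norm, Theorem \ref{thm:main} proves Conjectures 1.2 and 4.3 of \cite{LS22}. We state them as in \cite{Lat24,Mel25}, with $\Log k:=\max(1,\log k)$.

\begin{cor}\label{cor:ls}
Let $Z$ be a (non-symmetric) $n\times n$ matrix with independent centered entries such that $\|Z_{ij}\|_{L^{2q}}\le\kappa\|Z_{ij}\|_{L^q}<\infty$ for all $q\ge2$. Then
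\begin{align*}
\E\|Z\|\asymp{}&\max_i\sqrt{\sum_j\E Z_{ij}^2}+\max_j\sqrt{\sum_i\E Z_{ij}^2}\\
&+\max_{1\le k\le n}\min_{|I|\le k}\sup_{\|v\|,\|w\|\le1}
\Bigg\|\sum_{i,j\notin I}Z_{ij}v_iw_j\Bigg\|_{L^{\Log k}}
\end{align*}
with constants depending only on $\kappa$. In particular, the constants are universal for Rademacher matrices $Z_{ij}=a_{ij}\varepsilon_{ij}$.
\end{cor}

The lower bound here is due to \cite{LS22}; the upper bound is new. We also obtain a boundedness criterion, which was found for Gaussian entries in \cite[Corollary 1.2]{LvHY18} in terms of their means and variances. It requires no moment assumption.

\begin{cor}\label{cor:inf}
Let $(X_{ij})_{i,j\in\mathbb{N}}$ be symmetric with independent entries for $i\ge j$. Then $X$ is a.s.\ bounded on $\ell_2$ if the following conditions hold, and is a.s.\ unbounded if either fails:
\begin{enumerate}
\item[(i)] $\sup_i\sum_jX_{ij}^2<\infty$ a.s.;
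\item[(ii)] for each deterministic sequence $(u_k)$ of unit vectors with finite, pairwise disjoint supports, $\sup_k|\ip{u_k}{Xu_k}|<\infty$ a.s.
\end{enumerate}
\end{cor}

\begin{rem}\label{rem:mean}
Nonzero means are handled as in \cite[Remark 3.4]{LvHY18}: for any norm, $\E\|A+X\|\asymp\|A\|+\E\|X\|$ when $A$ is deterministic and $X$ is centered. A rectangular matrix $Z$ is handled through its dilation $\big(\begin{smallmatrix}0&Z\\Z^*&0\end{smallmatrix}\big)$, which has the same nonzero singular values, each repeated twice.
\end{rem}

\subsection{Probabilistic formulation}

The number $\rho_k(M)$ is at most the $k$th largest row norm of $M$. Together with \cite[Lemma 2.12]{LvHY18}, this gives
$\|\rho(M)\|_{\ell_p}\le\|M\|_{\ell_p(\ell_2)}\le\|M\|_{S_p}$ for $p\ge2$. In this range, we may therefore replace $\|\rho(X)\|_{\ell_p}$ by $\|X\|_{\ell_p(\ell_2)}$ in Theorem \ref{thm:main}. Completing $\bu$ to an orthonormal basis and using Remark \ref{rem:mean}, we find that for any independent integrable entries
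$$
\E\|X\|_{S_p}=\E\max_{U\in O(n)}\|XU\|_{\ell_p(\ell_2)}
\asymp\max_{U\in O(n)}\E\|XU\|_{\ell_p(\ell_2)},\qquad 2\le p\le\infty.
$$
Thus \eqref{eq:lvhy} always holds in a suitable deterministic basis. What is special about the Gaussian case is that the coordinate basis will do.

Theorem \ref{thm:main} rests on a more precise statement, which describes the spectrum at each level separately. Let
$$
N_M(t):=|\{k:s_k(M)>t\}|,\qquad D_M(t):=|\{k:\rho_k(M)>t\}|.
$$
Thus $D_M(t)$ is the least number of indices whose rows and columns must be deleted so that all remaining rows have length at most $t$.

\begin{thm}\label{thm:count}
Let $X$ be an $n\times n$ symmetric matrix whose entries $X_{ij}$, $i\ge j$, are independent and symmetrically distributed, and let
$$
\Psi(t):=\E D_X(t)+\sup_{\bu}\sum_k\PP[|\ip{u_k}{Xu_k}|>t].
$$
Then, for a universal constant $C$ and every $t>0$,
$$
C^{-1}\Psi(2t)\le\E N_X(t)\le C\,\Psi(t/C).
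$$
\end{thm}

\subsection{Main ideas of the proof}

The first step is a bound on $\E\Tr[X^{2p}]$. We forget the order in which a closed walk traverses its edges and retain only their multiplicities. The weight of the resulting multigraph factors, up to $C^p$, into the weight of a spanning tree and the weight of the remaining edges. The sum over trees is controlled by the row norms. Once the tree is fixed, the remaining edges live on at most $p+1$ known vertices, and their total weight is a moment of $\ip{g}{Xg}$ for a Gaussian vector $g$ on these vertices. As its dimension is at most $p+1$, we can replace $g$ by a unit vector at the cost of another factor $C^p$. Spanning trees were used to count connected sets in this context in \cite{BL06,Lat24}, and the link between Euler tours and Gaussian pairings is well known, see for example \cite{MR10}.

The second step removes the dimension by a version of the nearly block-diagonal decomposition of \cite[section 3.2]{LvHY18}. It was observed in \cite[Remark 4.5]{LS22} that this decomposition reduces the conjectures made there to a dimension-dependent bound. We apply it to the counting function instead of the norm. This allows us to discard large entries as a perturbation of low rank, which is why no regularity is needed.

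Finally, we show that $N_X(t)$ concentrates, and we merge the disjoint families belonging to different levels $t$ into a single family.

\subsection{Overview and notation}

Sections \ref{sec:moment}, \ref{sec:count} and \ref{sec:norm} carry out these three steps. Section \ref{sec:ext} gives a deterministic formula for all unitarily invariant norms of Gaussian and Rademacher matrices, and proves the two corollaries. There we also show that our comparison holds at the level of tail probabilities for $p=\infty$, but for no $2<p<\infty$.

We write $a\lesssim b$ when $a\le Cb$, and $a\asymp b$ when $a\lesssim b\lesssim a$. Here and below $C$ and $c$ are positive universal constants, which we do not optimize. Matrices are real, $\|\cdot\|$ is the Euclidean or operator norm, and $M_V:=(M_{ij}1_{i,j\in V})$. We use standard facts on singular values \cite{Bha97}, in particular
\begin{equation}\label{eq:weyl}
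N_{M+M'}(s+t)\le N_M(s)+N_{M'}(t),\qquad N_M(t)\le N_{M_{I^c}}(t)+2|I|,
\end{equation}
and that multiplication by contractions does not increase $N_M(t)$. We also use the following case of the Paley--Zygmund inequality: if $S$ is a sum of independent indicators with mean $\mu$, then
\begin{equation}\label{eq:pz}
\PP[S\ge\mu/2]\ge\tfrac18\min(1,\mu).
\end{equation}

\section{Moment estimates}\label{sec:moment}

Our upper bounds all derive from the following inequality.

\begin{thm}\label{thm:moment}
Let $Y$ be an $n\times n$ symmetric matrix with zero diagonal whose entries $Y_{ij}$, $i>j$, are independent and symmetrically distributed. Let $p\in\mathbb{N}$, and suppose that
$$
\E\|Ye_i\|^{2p}\le r^{2p},\qquad \E\ip{v}{Yv}^{2p}\le r^{2p}
$$
for all $i$ and all unit vectors $v$ with $|\supp v|\le p+1$. Then
$$
\E\Tr[Y^{2p}]\le n\,(256\,r)^{2p}.
$$
\end{thm}

Let $\bk=(k_e)$ denote a family of nonnegative integers indexed by the edges $e=\{i,j\}$ of the complete graph on $[n]$. We write $|\bk|=\sum_ek_e$, $d_i=\sum_{e\ni i}k_e$ and $V(\bk)=\{i:d_i>0\}$. We call $\bk$ \emph{connected}, or a \emph{tree}, if the graph on $V(\bk)$ with edges $\{e:k_e>0\}$ has this property. Its weight is
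$$
w(\bk):=\prod_i(2d_i-1)!!\,\prod_e\frac{\E Y_e^{2k_e}}{(2k_e)!},
\qquad\text{where }(2d-1)!!=\frac{(2d)!}{2^dd!}.
$$

\subsection{Euler tours}

\begin{lem}\label{lem:euler}
We have $\E\Tr[Y^{2p}]\le4p\sum w(\bk)$, where the sum is over all connected $\bk$ with $|\bk|=p$.
\end{lem}

\begin{proof}
Expand the trace as a sum over closed walks of length $2p$. A walk contributes only if it traverses each edge $e$ an even number $2k_e$ of times. In that case $\bk$ is connected, $|\bk|=p$, and the contribution is $\prod_e\E Y_e^{2k_e}$.

Fix $\bk$, and replace each $e$ by $2k_e$ distinguishable parallel edges. Each walk with multiplicities $2\bk$ gives $\prod_e(2k_e)!$ Euler tours of this multigraph, a tour being a sequence of oriented edges. Different walks give different tours. A tour pairs up the $2d_i$ edges at each vertex $i$, by matching edges that are cyclically consecutive. It is determined by these pairings and its first oriented edge. Hence there are at most $4p\prod_i(2d_i-1)!!$ tours, and the claim follows.
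\end{proof}

If the vertices are confined to a small set, we can afford to drop connectivity.

\begin{lem}\label{lem:local}
Let $1\le|V|\le p+1$ and $0\le m\le p$. Then
$$
\sum_{V(\bk)\subseteq V,\ |\bk|=m}w(\bk)\le8^pr^{2m}.
$$
\end{lem}

\begin{proof}
Let $g$ be a standard Gaussian vector in $\mathbb{R}^V$, independent of $Y$. We have $\frac12\ip{g}{Yg}=\sum_{\{i,j\}\subseteq V}Y_{ij}g_ig_j$ and $\E g_i^{2d}=(2d-1)!!$. By the multinomial formula and the symmetry of the $Y_e$, the sum in question equals
$$
\frac{\E(\frac12\ip{g}{Yg})^{2m}}{(2m)!}
\le r^{2m}\,\frac{\E(\frac12\|g\|^2)^{2m}}{(2m)!}
\le r^{2m}4^m\,\E e^{\|g\|^2/4}=r^{2m}4^m2^{|V|/2}.
$$
In the first inequality we conditioned on $g$ and used the assumption with $v=g/\|g\|$. It remains to note that $m\le p$ and $|V|/2\le p$.
\end{proof}

\subsection{Trees}

\begin{lem}\label{lem:tree}
For $1\le m\le p$, we have
$$
\sum_{\bk\text{ tree},\ |\bk|=m}w(\bk)\le n\,64^mr^{2m}.
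$$
\end{lem}

\begin{proof}
For a vector $x\in\mathbb{Z}_+^n$ with coordinate sum $|x|=c\le p$, put
$$
\pi_i(x):=c!\prod_j\frac{\E Y_{ij}^{2x_j}}{x_j!},\qquad\text{so that}\quad
\sum_{|x|=c}\pi_i(x)=\E\|Ye_i\|^{2c}\le r^{2c}.
$$
Root the tree $\bk$ at its smallest vertex. Let $x^i_j=k_{\{i,j\}}$ if $j$ is a child of $i$ and $x^i_j=0$ otherwise, and let $c_i=|x^i|$. Then $d_i-c_i$ is the multiplicity of the edge from $i$ to its parent, and vanishes at the root. Thus $\prod_i(d_i-c_i)!=\prod_ek_e!$. Using
$$
(2d_i-1)!!\le2^{d_i}d_i!\le4^{d_i}c_i!\,(d_i-c_i)!,\qquad(2k_e)!\ge(k_e!)^2,
$$
and $\sum_id_i=2m$, we obtain $w(\bk)\le16^m\prod_{i\in V(\bk)}\pi_i(x^i)$.

List the vertices $i_1,i_2,\ldots$ of the tree in breadth-first order, taking the children of each vertex in increasing order. There are at most $m+1$ of them. The sequence $(c_{i_1},c_{i_2},\ldots)$, padded with zeros to length $m+1$, has sum $m$, so it takes at most $\binom{2m}{m}\le4^m$ values. Fix this sequence and the root $i_1$. The tree is determined by the vectors $x^{i_1},x^{i_2},\ldots$, and the vertex $i_a$ is determined by the first $a-1$ of them. We may therefore sum over these vectors one at a time, starting from the last, and the sum over the $a$th contributes a factor at most $r^{2c_{i_a}}$. The product of these factors is $r^{2m}$, and there are $n$ choices for the root.
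\end{proof}

\subsection{Proof of Theorem \ref{thm:moment}}

For each connected $\bk$ with $|\bk|=p$, choose a spanning tree $T$ of its graph and put $k_e'=k_e1_{e\in T}$ and $\bk''=\bk-\bk'$. Then $\bk'$ is a tree, $V(\bk'')\subseteq V(\bk')$, and $|V(\bk')|\le p+1$. No edge appears in both $\bk'$ and $\bk''$, and
$$
\frac{(2d'+2d''-1)!!}{(2d'-1)!!\,(2d''-1)!!}
=\binom{2d'+2d''}{2d'}\bigg/\binom{d'+d''}{d'}\le4^{d'+d''}.
$$
Therefore $w(\bk)\le16^pw(\bk')w(\bk'')$. We apply Lemma \ref{lem:euler}, sum over $\bk''$ by Lemma \ref{lem:local}, and then sum over $\bk'$ by Lemma \ref{lem:tree}. This gives
$$
\E\Tr[Y^{2p}]\le4p\,16^p\sum_{m=1}^pn\,64^mr^{2m}\cdot8^pr^{2(p-m)}
\le4p^2\,2^{13p}\,n\,r^{2p}.
$$
As $4p^2\le8^p$, the theorem follows.\qed

\section{Singular value estimates}\label{sec:count}

In this section $X$ is as in Theorem \ref{thm:count}. The \emph{cost} of a unit vector $v$ at level $t>0$ is
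$$
c_t(v):=\frac{|\supp v|}{\PP[|\ip{v}{Xv}|>t]}\in[1,\infty].
$$
Define the nonincreasing functions
$$
\alpha(t):=\min_{I\subseteq[n]}\Bigg\{|I|+\sum_{i\notin I}\PP[\|X_{I^c}e_i\|>t]\Bigg\},
\qquad
\gamma(t):=\sup_{\bu}\sum_kc_t(u_k)^{-4}.
$$
We will prove the upper bound of Theorem \ref{thm:count} in the following form.

\begin{thm}\label{thm:upper}
There is a universal constant $C_1\ge1$ such that for all $t>0$
$$
\E N_X(C_1t)\le C_1(\alpha(t)+\gamma(t)).
$$
\end{thm}

Note that $\gamma(t)$ is at most the second term of $\Psi(t)$. The room gained by the fourth power will be needed in section \ref{sec:norm}.

We will often use the following \emph{reflection argument}. Suppose that $Y$ is obtained from $X$ by setting to zero a symmetric set of entries, which may depend on $(|X_{ij}|)$. Then $X':=2Y-X$ has the same law as $X$ conditionally on $(|X_{ij}|)$, and $Y=\frac12(X+X')$. Consequently
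\begin{equation}\label{eq:flip}
N_Y(t)\le N_X(t)+N_{X'}(t),\qquad
\PP[|\ip{v}{Yv}|>t]\le2\,\PP[|\ip{v}{Xv}|>t].
\end{equation}

\subsection{The upper bound}

We pass from tails to moments by a standard stopping argument of Kahane and Hoffmann-J{\o}rgensen, cf.\ \cite[section 6.2]{LT91}.

\begin{lem}\label{lem:hj}
Let $S$ be a finite sum of independent, symmetrically distributed vectors of Euclidean norm at most $1$. If $q\ge2$ and $\PP[\|S\|>1]\le\frac12e^{-q}$, then $\E\|S\|^q\le4^q$.
\end{lem}

\begin{proof}
Let $S_0=0,S_1,S_2,\ldots$ be the partial sums and $S^*=\max_l\|S_l\|$. L\'evy's inequality, applied after reordering the terms, gives $\PP[\max_{l>j}\|S_l-S_j\|>1]\le e^{-q}$ for every $j$. At the first time $j$ that $\|S_j\|>2m$, we have $\|S_j\|\le2m+1$. By independence, $\PP[S^*>2m+2]\le e^{-q}\,\PP[S^*>2m]$. Hence
$$
\E\|S\|^q\le\sum_{m\ge0}(2m+2)^qe^{-qm}\le2^q\sum_{m\ge0}(m+1)e^{-m}\le4^q.\qedhere
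$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By scaling we may take $t=1$. Deleting the set $I$ that attains the minimum in $\alpha(1)$ changes $N_X$ by at most $2\alpha(1)$ and does not increase $\gamma(1)$. It is therefore enough to prove $\E N_X(C)\lesssim\Lambda$ for every
$$
\Lambda>\sum_i\PP[\|Xe_i\|>1]+\gamma(1).
$$
Let $Y_{ij}:=X_{ij}1_{i\ne j,\,|X_{ij}|\le1}$. Then $X-Y$ is the sum of a diagonal matrix of norm at most $1$ and a matrix whose $i$th row vanishes unless $\|Xe_i\|>1$. The latter has expected rank at most $\Lambda$. By \eqref{eq:weyl}, it suffices to prove $\E N_Y(C)\lesssim\Lambda$.

\smallskip\noindent\textbf{Exceptional indices.}
For $\ell\ge0$ put
$$
p_\ell:=4^\ell,\qquad\eta_\ell:=\tfrac14e^{-2p_\ell},\qquad M_\ell:=e^{20p_\ell},
$$
so that $M_{\ell+1}=M_\ell^4$. Take a maximal disjoint family of vectors $v$ that satisfy $|\supp v|\le p_\ell+1$ and $\PP[|\ip{v}{Xv}|>1]>\eta_\ell$. It has at most $\Lambda(p_\ell+1)^4\eta_\ell^{-4}$ members. Let $A_\ell$ consist of their supports and of all $i$ with $\PP[\|Xe_i\|>1]>\eta_\ell$. Then
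$$
|A_\ell|\le\Lambda\big((p_\ell+1)^5\eta_\ell^{-4}+\eta_\ell^{-1}\big)
\le260\,e^{13p_\ell}\Lambda\le\tfrac12\Lambda M_\ell.
$$
Let $i\notin A_\ell$, and let $v$ be a unit vector supported on at most $p_\ell+1$ indices outside $A_\ell$. By maximality and \eqref{eq:flip}, Lemma \ref{lem:hj} applies with $q=2p_\ell$ to both $Ye_i=\sum_jY_{ij}e_j$ and $\ip{v}{Yv}=\sum_{j<j'}2v_jv_{j'}Y_{jj'}$. If $V\cap A_\ell=\varnothing$, we can thus apply Theorem \ref{thm:moment} with $r=4$ to the submatrix indexed by $V$. With $K:=1024\,e^{170}$, Markov's inequality gives
\begin{equation}\label{eq:block}
\E N_{Y_V}(K)\le|V|\,(1024/K)^{2p_\ell}=|V|\,M_\ell^{-17}
\qquad\text{if }V\cap A_\ell=\varnothing.
\end{equation}
As $|A_0|\lesssim\Lambda$, we may replace $Y$ by $Y_{A_0^c}$. Then \eqref{eq:block} still holds, and the variances $b_{ij}^2:=\E Y_{ij}^2$ satisfy $\sum_jb_{ij}^2\le16$ for every $i$.

\smallskip\noindent\textbf{The decomposition.}
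Let $V_0:=A_0$. Given $V_\ell$, put $V_{\ell+1}:=[n]$ if $\Lambda M_{\ell+1}\ge n$, and otherwise
$$
V_{\ell+1}:=V_\ell\cup A_{\ell+1}\cup\Bigg\{i:\sum_{j\in V_\ell}b_{ij}^2>M_\ell^{-2}\Bigg\}.
$$
The last set has at most $16M_\ell^2|V_\ell|$ elements, so $|V_\ell|\le\Lambda M_\ell$ for all $\ell$ by induction. The layers $L_\ell:=V_{\ell+1}\setminus V_\ell$, $\ell\ge0$, partition $A_0^c$, and
$$
Y=\sum_{\ell\text{ even}}Y_{L_\ell\cup L_{\ell+1}}+\sum_{\ell\text{ odd}}Y_{L_\ell\cup L_{\ell+1}}
-\sum_{\ell\ge1}Y_{L_\ell}+W+W^*,
$$
where $W_{ij}=Y_{ij}$ if $(i,j)\in\bigcup_\ell L_{\ell+1}\times V_\ell$ and $W_{ij}=0$ otherwise. Each of the three sums is block-diagonal. Its block with index $\ell$ avoids $A_\ell$ and has dimension at most $|V_{\ell+2}|\le\Lambda M_\ell^{16}$. By \eqref{eq:block}, each sum has on average at most $\Lambda\sum_\ell M_\ell^{-1}\le\Lambda$ singular values above $K$.

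\smallskip\noindent\textbf{The remainder.}
Write $W^*W=\Delta+O$, where $\Delta$ is the diagonal part. As $\Delta_{jj}\le\|Xe_j\|^2$, we have $\E N_\Delta(1)\le\Lambda$. The entries of $W$ are independent and centered, so
$$
\E N_O(1)\le\E\|O\|_{S_2}^2\le\sum_\ell\sum_{i\in L_{\ell+1}}\Bigg(\sum_{j\in V_\ell}b_{ij}^2\Bigg)^2
\le\sum_\ell16|V_\ell|M_\ell^{-2}\le\Lambda.
$$
Here we used that $L_{\ell+1}$ is disjoint from $V_{\ell+1}$. Thus $\E N_W(\sqrt2)\le2\Lambda$, and \eqref{eq:weyl} yields $\E N_Y(3K+2\sqrt2)\le7\Lambda$.
\end{proof}

\subsection{Random and deterministic deletions}

The set deleted in $\alpha(t)$ is deterministic, while the one deleted in $D_X(t)$ may depend on $X$. The next lemma shows that little is gained by this freedom.

\begin{lem}\label{lem:alpha}
For $t>0$ and $a:=\alpha(\sqrt2\,t)$, we have
$$
\PP[D_X(t)\ge a/160]\ge\tfrac1{96}\min(1,a).
$$
As $D_X(t)$ is an integer, it follows that $\alpha(\sqrt2\,t)\lesssim\E D_X(t)$.
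\end{lem}

\begin{proof}
Take $t=1$, write $D=D_X(1)$, and let $J$ be a random set of size $D$ such that all rows of $X_{J^c}$ have length at most $1$. Put $z_{ij}:=\min(X_{ij}^2,1)$. Let $F\subseteq[n]^2$ be a deterministic symmetric set that is maximal subject to $\sum_{j:(i,j)\in F}\E z_{ij}\le5$ for all $i$. Let $I$ be the set of those $i$ for which this sum exceeds $4$. By maximality $I^c\times I^c\subseteq F$, so that $\sum_{j\notin I}\E z_{ij}\le4$ for $i\notin I$. With
$$
B:=\{i\notin I:\|X_{I^c}e_i\|^2>2\}
$$
we have $a\le|I|+\E|B|$. It thus suffices to prove that $\PP[D\ge m/80]\ge\min(1,m)/48$ both for $m=|I|$ and for $m=\E|B|$. We may assume $m>0$.

\smallskip\noindent\textbf{The case $m=|I|$.}
Let $Z_i$ be the sum of $z_{ij}$ over all $j$ with $(i,j)\in F\setminus(I^c\times I^c)$. Then $\E Z_i^2\le\E Z_i+(\E Z_i)^2\le6\,\E Z_i$ and $\sum_i\E Z_i\le2\sum_{i\in I}\E Z_i\le10m$. Hence $\E\|Z\|^2\le60m$. Separating the pairs $(i,j)$ that avoid $J$ from the others, we get
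$$
\sum_{i\in I}Z_i\le m+2\sum_{i\in J}Z_i\le m+2\sqrt D\,\|Z\|.
$$
The left side is also at most $\sqrt m\,\|Z\|$, so we may replace $D$ by $\min(D,m)$ here. Taking expectations gives $4m\le m+2(60m\,\E\min(D,m))^{1/2}$. Thus $\E\min(D,m)\ge3m/80$, which implies $\PP[D\ge m/80]\ge1/40$.

\smallskip\noindent\textbf{The case $m=\E|B|$.}
For $j\notin I$, now let $Z_j:=\sum_{i\notin I}z_{ij}$, so that $\E Z_j^2\le20$. If $i\in B\setminus J$, then $\sum_{j\in J\setminus I}X_{ij}^2>1$, and so $\sum_{j\in J\setminus I}z_{ij}\ge1$. Consequently
$$
|B|\le D+\sum_{j\in J\setminus I}Z_j\le14D+H,\qquad H:=\sum_{j\notin I}(Z_j-13)_+.
$$
Stop the sum $Z_j$ when it first exceeds $2$. Its value is then at most $3$, so that
$$
\E(Z_j-13)_+\le\PP[Z_j>2]\,\E(Z_j-10)_+\le\PP[j\in B]\,\frac{\E Z_j^2}{40}.
$$
Hence $\E H\le m/2$. For $\Omega:=\{D\ge m/56\}$, we conclude that $\E[|B|1_\Omega]\ge m/4$.

For $i\ne j$, the indicators $f_i=1_{i\in B}$ and $f_j$ share only the variable $X_{ij}$. Their covariance is thus at most $\frac12(\Var\E[f_i|X_{ij}]+\Var\E[f_j|X_{ij}])$. By independence $\sum_j\Var\E[f_i|X_{ij}]\le\Var f_i$, and so $\Var|B|\le2m$. The Cauchy--Schwarz inequality now gives $\PP[\Omega]\ge m/(16(m+2))\ge\min(1,m)/48$.
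\end{proof}

\subsection{The lower bound}

\begin{lem}\label{lem:lower}
Conditionally on $(|X_{ij}|)$, for each $t>0$ we have $N_X(t/2)\ge D_X(t)/128$ with probability at least $\frac14$.
\end{lem}

\begin{proof}
Take $t=1$ and regard the $|X_{ij}|$ as fixed. Choose a maximal collection of disjoint sets $\{i,j\}$ with $|X_{ij}|>1$, where $i=j$ is allowed, and let $I_1$ be their union. Retaining only the corresponding entries of $X$ gives a matrix with $|I_1|$ singular values above $1$.

Next, let $Y$ retain a symmetric set of entries with $|X_{ij}|\le1$ that is maximal subject to $\|Ye_i\|^2\le2$ for all $i$, and let $I_2:=\{i:\|Ye_i\|>1\}$. By maximality, $Y_{ij}=X_{ij}$ for $i,j\notin I_1\cup I_2$. Hence $D_X(1)\le|I_1|+|I_2|$. The positive semidefinite matrix $G:=(Y^2)_{I_2}$ satisfies $\Tr G\ge|I_2|$ and
$$
\E\Tr[G^2]\le\sum_{i\in I_2}\Bigg(\|Ye_i\|^4+\sum_{j\ne i}\sum_lY_{il}^2Y_{lj}^2\Bigg)\le8|I_2|.
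$$
With probability at least $\frac12$, we have $\Tr[G^2]\le16|I_2|$. On this event
$$
|I_2|\le\Tr G\le\tfrac14|I_2|+\big(16|I_2|\,N_G(\tfrac14)\big)^{1/2},
$$
so that $N_Y(\frac12)\ge N_G(\frac14)\ge|I_2|/32$. One of our two matrices therefore has at least $D_X(1)/64$ singular values above $\frac12$ with probability at least $\frac12$. Now apply \eqref{eq:flip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The upper bound follows from Theorem \ref{thm:upper} and Lemma \ref{lem:alpha}. Lemma \ref{lem:lower} gives $\E D_X(2t)\lesssim\E N_X(t)$. For a disjoint family $\bu$, the matrix $(\ip{u_k}{Xu_l})_{k,l}$ is a compression of $X$ with independent, symmetrically distributed entries. Applying \eqref{eq:flip} to its diagonal part gives $\sum_k\PP[|\ip{u_k}{Xu_k}|>t]\le2\,\E N_X(t)$.
\end{proof}

\section{Norm estimates}\label{sec:norm}

We now prove Theorem \ref{thm:main}. Multiplying the entries by independent random signs does not change $\rho(X)$, and changes the $L^p$-norm of any seminorm of $X$ by a factor at most $2$ \cite[Lemma 6.3]{LT91}. \emph{In this section we may thus assume that the entries are symmetrically distributed.}

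We write $x^*$ for the nonincreasing rearrangement of $(|x_k|)$. Symmetric norms are monotone and satisfy $\|(x_{\lceil k/m\rceil})_{k\le n}\|_E\le m\|x\|_E$ for $m\in\mathbb{N}$. By Jensen's inequality, every random vector $y$ then satisfies, for $0<c\le1$,
\begin{equation}\label{eq:dilate}
\big\|(\E y^*_{\lceil ck\rceil})_{k\le n}\big\|_E\le\lceil1/c\rceil\,\E\|y\|_E.
\end{equation}

\subsection{Concentration of the counting function}

\begin{lem}\label{lem:conc}
If $\E N_X(t)\le\varepsilon k$ with $\varepsilon\le\frac12$, then $\PP[s_k(X)>et]\le32\varepsilon/k$.
\end{lem}

\begin{proof}
Take $t=1$. Let $f(M):=\sum_l\min(1,\log_+s_l(M))$, so that $N_M(e)\le f(M)\le N_M(1)$. Let $X^i:=X_{[n]\setminus\{i\}}$, and let $P$ be the spectral projection of $X$ for the set $\{|\lambda|>1\}$. We claim that
\begin{equation}\label{eq:incr}
0\le f(X)-f(X^i)\le\min(2,4P_{ii}).
\end{equation}
The bounds $0$ and $2$ follow from $s_{l+2}(X)\le s_l(X^i)\le s_l(X)$, so we may assume $P_{ii}\le\frac12$. Let $A$ be the restriction of $X$ to the range of $P$, and let $v=Pe_i$. Then $f(A)=f(X)$ and $\|v\|^2=P_{ii}$. On the range of $P$,
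$$
PX^iP=B+(X_{ii}-\ip{v}{Av})\,vv^*,\qquad B:=(1-vv^*)A(1-vv^*).
$$
As $s_l(B)\le s_l(A)$ for all $l$, comparing determinants gives
$$
f(A)-f(B)\le\sum_l\log\frac{s_l(A)}{s_l(B)}=-2\log(1-P_{ii})\le3P_{ii}.
$$
Moreover, $|X_{ii}-\ip{v}{Av}|=|\ip{e_i}{X(1-P)e_i}|\le1$. By Mirsky's inequality $\sum_l|s_l(M)-s_l(M')|\le\|M-M'\|_{S_1}$, the function $f$ is $1$-Lipschitz for the $S_1$-norm. Hence $f(X^i)\ge f(PX^iP)\ge f(B)-P_{ii}$, which proves \eqref{eq:incr}.

The vectors $(X_{ij})_{j\le i}$, $i\in[n]$, are independent, and $X^i$ does not depend on the $i$th. The Efron--Stein inequality \cite[Theorem 3.1]{BLM13} yields
$$
\Var f(X)\le\sum_i\E(f(X)-f(X^i))^2\le8\,\E\Tr P\le8\varepsilon k.
$$
If $s_k(X)>e$, then $f(X)-\E f(X)\ge k/2$. We conclude by Chebyshev's inequality.
\end{proof}

As in the study of symmetric norms of independent sequences \cite{MS02}, we pass to quantiles. Let $\delta:=1/(1536\,C_1)$ and
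$$
t_k:=\inf\{t>0:\alpha(t)+\gamma(t)\le\delta k\},\qquad1\le k\le n.
$$
These numbers are finite, since $\alpha(t)+\gamma(t)\le2n\,\PP[\|X\|>t]$.

\begin{cor}\label{cor:quantile}
For every symmetric norm, $\PP[\|X\|_{S_E}>C\|(t_k)\|_E]\le\frac1{24}$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:upper} and Lemma \ref{lem:conc} for $t>t_k$, and let $t\downarrow t_k$. This gives $\PP[s_k(X)>eC_1t_k]\le1/(48k)$. Summing over powers of two, we find that with probability at least $\frac{23}{24}$ we have $s_k(X)\le eC_1t_{\lceil k/2\rceil}$ for all $k\le n$.
\end{proof}

\subsection{A single disjoint family}

\begin{prop}\label{prop:family}
There are a universal constant $0<c\le1$ and a disjoint family $\bu$ such that
$$
t_k\lesssim\E\rho_{\lceil ck\rceil}(X)+\E X[\bu]^*_{\lceil ck\rceil}\qquad\text{for all }k\le n.
$$
\end{prop}

\begin{proof}
By monotonicity it suffices to consider powers of two $k$ with $t_k>0$. Put $\tau_k=t_k/2$, so that $\alpha(\tau_k)+\gamma(\tau_k)>\delta k$. If $\alpha(\tau_k)\ge\delta k/2$, then Lemma \ref{lem:alpha} shows that $\rho_{\lceil\delta k/320\rceil}(X)>\tau_k/\sqrt2$ with probability at least $\delta/192$, as required.

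Let $\mathcal K$ be the set of the remaining $k$, and put $\vartheta:=\delta/44$. For $k\in\mathcal K$ there is a disjoint family whose members $v$ satisfy $\sum_vc_{\tau_k}(v)^{-4}>22\vartheta k$. Hence there is $a_k\in\{1,2,4,\ldots\}$ such that at least $11\vartheta ka_k^3$ members have cost in $[a_k,2a_k)$. Call these the $k$-\emph{candidates}. Each of them satisfies
$$
|\supp v|\le2a_k,\qquad\PP[|\ip{v}{Xv}|>\tau_k]\ge1/(2a_k).
$$

Go through $\mathcal K$ in increasing order of $ka_k^3$. At stage $k$, add to $\bu$ exactly $\lfloor\vartheta ka_k\rfloor$ of the $k$-candidates whose supports avoid those already chosen. To see that this is possible, put $A=ka_k^3$. An earlier stage $k'$ has $k'\le A$ and used at most $2\vartheta k'a_{k'}^2\le2\vartheta(k')^{1/3}A^{2/3}$ indices. As the $k'$ are distinct powers of two, at most $10\vartheta A$ indices have been used in all. Each of them rules out at most one $k$-candidate, so at least $\vartheta A\ge\vartheta ka_k$ candidates remain.

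If $\vartheta ka_k\ge1$, then the number of coordinates of $X[\bu]$ of modulus greater than $\tau_k$ has mean at least $\vartheta k/4$. By \eqref{eq:pz}, $\E X[\bu]^*_{\lceil\vartheta k/8\rceil}\gtrsim\tau_k$. If $\vartheta ka_k<1$, then $\lceil\vartheta k\rceil=1$ and $a_k<1/\vartheta$. Applying $|\ip{v}{Xv}|\le|\supp v|\,\rho_1(X)$ to any $k$-candidate gives $\E\rho_1(X)\ge\vartheta^2\tau_k/4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Lower bounds]
The diagonal part of a matrix is an average of its conjugates by diagonal sign matrices. Applying this to $(\ip{u_k}{Xu_l})_{k,l}$ shows that $\|X[\bu]\|_E\le\|X\|_{S_E}$ for every disjoint family. Next, $D_X(t)\ge k$ for $t<\rho_k(X)$. By Lemma \ref{lem:lower}, the conditional expectation of $s_{\lceil k/128\rceil}(X)$ given $(|X_{ij}|)$ is therefore at least $\rho_k(X)/8$. Using \eqref{eq:dilate} conditionally gives $\E\|\rho(X)\|_E\lesssim\E\|X\|_{S_E}$. The corresponding bound for $p$th moments follows from Theorem \ref{thm:count} and
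\begin{equation}\label{eq:layer}
\|X\|_{S_p}^p=\int_0^\infty pt^{p-1}N_X(t)\,dt,\qquad
\|\rho(X)\|_{\ell_p}^p=\int_0^\infty pt^{p-1}D_X(t)\,dt.
\end{equation}
This proves both lower bounds.
\end{proof}

\begin{proof}[Upper bound for the expected norms]
The Hoffmann-J{\o}rgensen inequality \cite[Proposition 6.8]{LT91} states that a sum $S=\sum_lS_l$ of independent symmetric vectors in a normed space satisfies $\E\|S\|\le6\,\E\max_l\|S_l\|+6s$ whenever $\PP[\|S\|>s]\le\frac1{24}$. We regard $X$ as a sum over its independent entries. Each term has $S_E$-norm at most $2\rho_1(X)\|e_1\|_E\le2\|\rho(X)\|_E$. Corollary \ref{cor:quantile} then gives
$$
\E\|X\|_{S_E}\lesssim\E\|\rho(X)\|_E+\|(t_k)\|_E,
$$
and we conclude by Proposition \ref{prop:family} and \eqref{eq:dilate}.
\end{proof}

\begin{proof}[Upper bound for the moments]
We may assume that the entries lie in $L^p$, as otherwise both sides are infinite. By \eqref{eq:layer}, Theorem \ref{thm:upper} and Lemma \ref{lem:alpha},
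$$
\E\|X\|_{S_p}^p\le C^p\bigg(\E\|\rho(X)\|_{\ell_p}^p+\int_0^\infty pt^{p-1}\gamma(t)\,dt\bigg).
$$
For a unit vector $v$, let $h(v):=\E|\ip{v}{Xv}|^p/|\supp v|$. Choose $u_1,u_2,\ldots$ successively until their supports cover $[n]$, so that $u_k$ maximizes $h$ up to a factor $2$ among the unit vectors supported on the unused indices. Put $y_i:=h(u_k)$ for $i\in\supp u_k$. Then $\sum_iy_i=\E\|X[\bu]\|_{\ell_p}^p$.

Any unit vector $v$ was still available when the first $u_k$ meeting its support was chosen. Hence $h(v)\le2y_i$ for some $i\in\supp v$, and Markov's inequality gives $c_t(v)^{-1}\le\min(1,2y_it^{-p})$. Distinct members of a disjoint family give distinct indices $i$. Therefore
$$
\int_0^\infty pt^{p-1}\gamma(t)\,dt\le\sum_i\int_0^\infty\min(1,2y_i/s)^4\,ds
=\tfrac83\,\E\|X[\bu]\|_{\ell_p}^p.\qedhere
$$
\end{proof}

\section{Extensions and complements}\label{sec:ext}

\subsection{Gaussian and Rademacher matrices}\label{sec:explicit}

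Suppose first that the entries are centered Gaussian. Given a disjoint family, let $\xi_k$ be an entry of largest variance in $\supp u_k\times\supp u_k$. The $\xi_k$ are independent, $\Var\ip{u_k}{Xu_k}\le2\Var\xi_k$, and $\xi_k^*\le\rho_k(X)$. The terms involving $\bu$ can therefore be omitted in Theorems \ref{thm:main} and \ref{thm:count}. In particular,
$$
\E\|X\|_{S_E}\asymp\E\|\rho(X)\|_E
$$
for every symmetric norm, which contains \eqref{eq:lvhy}. The next result extends the explicit formula for $\E\|X\|_{S_p}$ in \cite[Theorem 1.1]{LvHY18} to all these norms and to random signs.

\begin{thm}\label{thm:explicit}
Let $X$ be symmetric with $X_{ij}=b_{ij}h_{ij}$, where $b_{ij}\ge0$ and the $h_{ij}$, $i\ge j$, are either i.i.d.\ standard Gaussian or i.i.d.\ Rademacher variables. Put
\begin{align*}
R_m(q)&:=\min_{|I|<m}\ \max_{\|v\|=1,\ v|_I=0}\|\ip{v}{Xv}\|_{L^q},\\
\theta_k&:=\rho_k(b)+\max_{k\le m\le n}R_m(2+\log(m/k)).
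\end{align*}
Then $\E\|X\|_{S_E}\asymp\|(\theta_k)\|_E$ for every symmetric norm.
\end{thm}

In the Gaussian case, $R_m(q)\asymp\sqrt q\,\min_{|I|<m}\max_{i,j\notin I}b_{ij}$.

\begin{proof}[Proof of the upper bound]
Fix $k$ and $\theta>\theta_k$, and let $L$ be a large universal constant. For each $\ell\ge0$ there is a set $I_\ell$ with $|I_\ell|<e^\ell k$ such that $\|\ip{v}{Xv}\|_{L^{2+\ell}}\le\theta$ for all unit vectors $v$ vanishing on $I_\ell$. We take $I_\ell=[n]$ when $e^\ell k>n$. Group the members of a disjoint family by the first $I_\ell$ that their support meets. Markov's inequality gives
$$
\gamma(L\theta)\le k-1+\sum_{\ell\ge1}e^\ell k\,L^{-1-\ell}\le k-1+k/L.
$$
Let $J$ attain the minimum in $\rho_k(b)$. In the Rademacher case, $\alpha(L\theta)\le|J|\le k-1$. In the Gaussian case, put $\mu_i:=\max_{j\notin J}b_{ij}\le\theta$ for $i\notin J$. Gaussian concentration gives
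$$
\PP[\|X_{J^c}e_i\|>L\theta]\le\exp(-(L-1)^2\theta^2/2\mu_i^2).
$$
For some $C\ge1$, we have $b_{ij}\le C\theta/\sqrt{2+\ell}$ whenever $i,j\notin I_\ell$, and each column of $b_{J^c}$ has at most $2+\ell$ entries exceeding this bound. Hence at most $(3+\ell)e^\ell k$ indices satisfy $\mu_i>C\theta/\sqrt{2+\ell}$. Grouping the indices by the first such $\ell$, we get
$$
\alpha(L\theta)\le k-1+\sum_{\ell\ge0}(3+\ell)e^\ell k\,e^{-cL^2(1+\ell)}\le k-1+k/L.
$$
If also $L\ge2/\delta$, then in both cases $\alpha(L\theta)+\gamma(L\theta)\le3(k-1)+\delta$. This implies $t_j\le L\theta_{\lceil j/m\rceil}$ for all $j$, where $m=\lceil3/\delta\rceil$, and so $\|(t_j)\|_E\lesssim\|(\theta_k)\|_E$.

Finally, $\E\|X\|_{S_E}^2\le2(\E\|X\|_{S_E})^2$ for Rademacher sums \cite{LO94}, and hence for Gaussian sums by the central limit theorem. By the Paley--Zygmund inequality, $\|X\|_{S_E}\ge\frac12\E\|X\|_{S_E}$ with probability at least $\frac18$. We conclude by Corollary \ref{cor:quantile}.
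\end{proof}

\begin{proof}[Proof of the lower bound]
We adapt the proof of \cite[Theorem 1.1]{LS22}. We use that $\|S\|_{L^q}\le\sqrt{(q-1)/(q'-1)}\,\|S\|_{L^{q'}}$ for $q\ge q'\ge2$ and any Gaussian or Rademacher sum $S$.

By Jensen's inequality and Theorem \ref{thm:main}, $\E\|X\|_{S_E}\gtrsim\E\|(b_{ij}\varepsilon_{ij})\|_{S_E}\gtrsim\|\rho(b)\|_E$. Fix $k\le m\le n$, and put $q=2+\log(m/k)$, $R=R_m(q)$ and $\sigma=\rho_{\lceil k/2\rceil}(b)$. By \eqref{eq:dilate}, it suffices to show that $R>4\sigma$ implies $R\lesssim\E s_{\lceil ck\rceil}(X)$.

Let $J$ attain the minimum that defines $\sigma$, so that $|J|<m/2$. For any $I\supseteq J$ with $|I|<m$, there is a unit vector $v$ vanishing on $I$ with $\|\ip{v}{Xv}\|_{L^q}\ge R$. Let $v'$ retain the at most $q$ coordinates with $v_i^2\ge1/q$. The difference $\ip{v}{Xv}-\ip{v'}{Xv'}$ has variance at most $4\sigma^2/q$, and so has $L^q$-norm at most $2\sigma\le R/2$. We normalize $v'$, add its support to $I$, and repeat. Starting from $I=J$, this produces a disjoint family $\bu$ of at least $m/(2q)$ vectors such that each $\xi=\ip{u_l}{Xu_l}$ satisfies $\|\xi\|_{L^q}\ge R/2$.

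With $q'=\max(2,q/10)$ we have $\|\xi\|_{L^{q'}}\gtrsim R$. The Paley--Zygmund inequality for $|\xi|^{q'}$ gives $\PP[|\xi|>cR]\ge\frac123^{-q'}\gtrsim e^{-q/2}$. The number of coordinates of $X[\bu]$ of modulus greater than $cR$ thus has mean $\gtrsim me^{-q/2}/q\gtrsim k$. Apply \eqref{eq:pz}, and then apply \eqref{eq:flip} to the diagonal of $(\ip{u_l}{Xu_{l'}})_{l,l'}$. This shows that $N_X(cR)\gtrsim k$ with probability $\gtrsim1$.
\end{proof}

\subsection{Proof of Corollaries \ref{cor:ls} and \ref{cor:inf}}

\begin{lem}\label{lem:max}
Let $\zeta_l$ be finitely many nonnegative random variables with $\E\zeta_l\le A$. Suppose that for each $k\in\mathbb{N}$, all but at most $2k^3$ of them satisfy $\|\zeta_l\|_{L^{\Log k}}\le A$. Then $\E\max_l\zeta_l\lesssim A$.
\end{lem}

\begin{proof}
Number the variables in increasing order of $\sup\{q:\|\zeta_l\|_{L^q}\le A\}$. Then $\|\zeta_l\|_{L^{q_l}}\le A$ with $q_l=\max(1,c\log l)$. For $L=e^{2/c}$ we obtain $\E(\zeta_l-LA)_+\le AL^{1-q_l}\le ALl^{-2}$, and it remains to sum over $l$.
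\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ls}]
The lower bound is \cite[Theorems 1.1 and 4.1]{LS22}. For the upper bound, denote the sum of the first two terms by $\sigma$ and the third term by $R$, and let $I_k$ attain the minimum for $k\le n$. Theorem \ref{thm:main}, applied to the dilation of $Z$, gives
$$
\E\|Z\|\lesssim\E\max_i\|Z^*e_i\|+\E\max_j\|Ze_j\|+\E\max_l|\ip{v_l}{Zw_l}|,
$$
where $\|v_l\|,\|w_l\|\le1$, the $v_l$ have disjoint supports, and so do the $w_l$. We apply Lemma \ref{lem:max} to each term. As each maximum has at most $2n$ terms, only $k\le n$ needs to be considered.

We have $\|\ip{v_l}{Zw_l}\|_{L^2}\le\sigma$. For all but at most $2k$ values of $l$, both $v_l$ and $w_l$ vanish on $I_k$, and then $\|\ip{v_l}{Zw_l}\|_{L^{\Log k}}\le R$. The last term is thus $\lesssim\sigma+R$. This completes the Rademacher case, in which the row and column norms are deterministic.

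In general, the comparison of weak and strong moments for independent coordinates with regular moments \cite[Theorem 1.1]{LSt18} gives, for $q\ge1$,
$$
(\E\|Z^*e_i\|^q)^{1/q}\le C_\kappa\Bigg(\E\|Z^*e_i\|+\sup_{\|w\|\le1}\Bigg\|\sum_jZ_{ij}w_j\Bigg\|_{L^q}\Bigg),
$$
and $\E\|Z^*e_i\|\le\sigma$. Take $q=\Log k$. All but at most $2k^3$ indices $i$ satisfy $i\notin I_k$ and $\sum_{j\in I_k}\E Z_{ij}^2\le\sigma^2/k^2$. For these $i$, the sum over $j\notin I_k$ has $L^q$-norm at most $R$. As $\|Z_{ij}\|_{L^q}\le q^{\log_2\kappa}\|Z_{ij}\|_{L^2}$, the sum over $j\in I_k$ has $L^q$-norm at most $q^{\log_2\kappa}\sigma/k\le C_\kappa\sigma$. Lemma \ref{lem:max} now bounds the first term, and the second is treated in the same way.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inf}]
Boundedness is a tail event, and it clearly implies (i) and (ii). It remains to show that under (i) and (ii), $X$ is bounded with positive probability.

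Suppose first that the entries are symmetrically distributed, and put $\varepsilon=1/(4C_1)$. Each of the sequences $(\sum_{j\ge i}X_{ij}^2)_i$ and $(\sum_{j<i}X_{ij}^2)_i$ has independent terms and is a.s.\ bounded. Hence $\sum_i\PP[\|Xe_i\|>t]<\infty$ for large $t$. Next, there are $m$ and $t$ such that $\sum_k\PP[|\ip{u_k}{Xu_k}|>t]\le\varepsilon$ for every disjoint family supported in a finite subset of $(m,\infty)$. Otherwise, we could concatenate families that violate this bound for $t=1,2,\ldots$, each supported beyond the previous one, and the Borel--Cantelli lemma would contradict (ii).

For large $m$ and $t$, every finite principal submatrix with indices in $(m,\infty)$ thus has $\alpha(t)+\gamma(t)\le2\varepsilon$. By Theorem \ref{thm:upper} and monotone convergence, $\|X_{(m,\infty)}\|\le C_1t$ with probability at least $\frac12$. The first $m$ rows lie in $\ell_2$, so $X$ is then bounded.

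In general, let $X'$ be an independent copy of $X$. Then $X-X'$ satisfies (i) and (ii), and so is a.s.\ bounded. By Fubini's theorem, $X-A$ is a.s.\ bounded for some deterministic symmetric $A$, which must then also satisfy (i) and (ii). If $A$ were unbounded, then by (i) so would be $A_{(m,\infty)}$ for every $m$. We could then choose unit vectors $u_k$ with successive finite supports and $|\ip{u_k}{Au_k}|\ge k$, contrary to (ii). Thus $A$ is bounded, and $X$ is a.s.\ bounded.
\end{proof}

\subsection{Tail probabilities}

For Gaussian matrices, \cite[Corollary 1.4]{LvHY18} compares the entire distributions of $\|X\|_{S_p}$ and $\|X\|_{\ell_p(\ell_2)}$. For symmetrically distributed entries, the analogous statement would be that for all $t>0$
\begin{equation}\label{eq:tail}
\PP[\|X\|_{S_p}>Ct]\lesssim\PP[\|X\|_{\ell_p(\ell_2)}>t]+\sup_{\bu}\PP[\|X[\bu]\|_{\ell_p}>t].
\end{equation}
This is trivial for $p=2$. It also holds for the operator norm.

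\begin{cor}
Under the assumptions of Theorem \ref{thm:count}, \eqref{eq:tail} holds for $p=\infty$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:upper},
$$
\PP[\|X\|>\sqrt2\,C_1t]\lesssim\min(1,\alpha(\sqrt2\,t))+\min(1,\gamma(t)).
$$
By Lemma \ref{lem:alpha}, the first term is $\lesssim\PP[D_X(t)\ge1]=\PP[\max_i\|Xe_i\|>t]$. By \eqref{eq:pz}, the second is $\lesssim\sup_\bu\PP[\|X[\bu]\|_{\ell_\infty}>t]$.
\end{proof}

For every $2<p<\infty$, however, \eqref{eq:tail} is false, even for Rademacher matrices and with constants depending on $p$.

\begin{example}
For $0<\lambda<1$, let $b$ be the $d$-fold tensor power of $\frac12\big(\begin{smallmatrix}1+\lambda&1-\lambda\\1-\lambda&1+\lambda\end{smallmatrix}\big)$, that is, the noise operator on the discrete cube. Let $X_{ij}=b_{ij}\varepsilon_{ij}$. As $p>2$, we can fix $\lambda$ so small that $2(\frac{1+\lambda^2}2)^{p/2}\le1$ and $p\,\frac{1-\lambda}{1+\lambda}\ge1$. Each of the $2^d$ rows has squared length $(\frac{1+\lambda^2}{2})^d$, so the first condition gives $\|X\|_{\ell_p(\ell_2)}\le1$. The hypercontractive inequality states that $\E[f\cdot bf]\le\|f\|_{L^{1+\lambda}}^2$ for the uniform measure on the cube \cite[Chapter 9]{OD14}. Together with H\"older's inequality, it shows that every unit vector $v$ satisfies
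$$
|\ip{v}{Xv}|\le\sum_{i,j}b_{ij}|v_i||v_j|\le\big(2^{-d}|\supp v|\big)^{\frac{1-\lambda}{1+\lambda}}.
$$
By the second condition, $\|X[\bu]\|_{\ell_p}\le1$ for every disjoint family. The right side of \eqref{eq:tail} therefore vanishes at $t=1$. But $X=b$ with positive probability, and $\|b\|_{S_p}=(1+\lambda^p)^{d/p}\to\infty$ as $d\to\infty$.
\end{example}

The same example shows that for $2<p<\infty$, the comparison of Theorem \ref{thm:main} cannot hold for moments of all orders with a constant independent of the order.

\end{document}
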